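\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\ve}{\varepsilon}
\newcommand{\tp}{\operatorname{type}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}

\begin{center}
{\LARGE Closed rectifiable curves in $\R^3$: a complete description of their Bloch varieties, Darboux transformations and the periodic problem for the Filament Equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Grinevich and Schmidt expressed the closedness of a smooth curve with non-vanishing curvature through its Bloch variety. We extend their criterion to all rectifiable curves and determine exactly which Bloch varieties occur. For curves which do not retrace themselves, the only conditions are that the discriminant is real and bounded by $1$ on the real line, has exponential type equal to the length, and satisfies the closing conditions.

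This description is used to solve the periodic problem for the Filament Equation. The flow extends continuously to a closed rectifiable curve if and only if the curve does not retrace itself. A closed polygon with commensurable sides becomes a polygon again at every rational time.
\end{abstract}

\section{Introduction}

This article is devoted to closed solutions of the Filament Equation
\begin{equation}\label{fil}
\gamma_t=\gamma_s\times\gamma_{ss},\qquad |\gamma_s|=1,\qquad \gamma(s+l,t)=\gamma(s,t),
\end{equation}
and to the spectral problem attached to them. The equation models a thin vortex in an ideal fluid. H.~Hasimoto \cite{Has} transformed it into the focusing Nonlinear Schr\"odinger Equation for a potential $q$ built from the curvature and the torsion.

A periodic potential and a real point $\Lambda_0$ of the spectral plane determine a curve, which as a rule is not closed. P.~G.~Grinevich and M.~U.~Schmidt \cite{GS} proved that, for smooth $q$ without zeros, it closes exactly when $\Lambda_0$ is a double point of the Bloch variety at which the quasimomentum differential vanishes. Their criterion underlies the work of A.~Calini and T.~Ivey on finite-gap filaments \cite{CI}, and the approximation theorems of Grinevich \cite{Gr} and of S.~Klein and M.~Kilian \cite{KK}. The last paper allows $q\in L^2$. In the same class, periodic spectra of non-selfadjoint Dirac operators were described by V.~Tkachenko \cite{Tk} and A.~Makin \cite{Ma}.

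These results concern operators which are asymptotically close to the free one. For a polygon, and still more for a general curve of finite length, there are no such asymptotics. Two questions arise.
\begin{enumerate}
\item Which Bloch varieties belong to closed rectifiable curves, and which curves lie over a given variety?
\item For which closed rectifiable curves does (\ref{fil}) define an evolution?
\end{enumerate}

The second question was studied by R.~L.~Jerrard and D.~Smets \cite{JS}. They constructed global measure-valued solutions and proved weak-strong uniqueness for smooth embedded ones. They left open whether limits of smooth solutions can lose mass or develop oscillations. F.~de la Hoz and L.~Vega \cite{HV} gave algebraic and numerical evidence, assuming uniqueness, that a regular polygon becomes a polygon again at rational times. V.~Banica and L.~Vega \cite{BV} constructed the evolution of non-closed polygonal lines whose corners flatten at infinity.

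We answer both questions. The relevant class consists of the reduced curves, which are those that never retrace a piece of themselves. It contains all rectifiable Jordan curves. Theorem~\ref{main} in Section~\ref{sec:main} removes the hypotheses of \cite{GS} and supplies the converse: it lists all Bloch varieties and all reduced curves over each of them. In Section~\ref{sec:flow} we deduce that (\ref{fil}) is globally well posed on reduced closed curves (Theorem~\ref{flow}). In Section~\ref{sec:poly} we prove the recurrence of polygons (Theorem~\ref{talbot}) and show that continuity of the flow fails at every non-reduced curve (Theorem~\ref{sharp}).

Several ideas are borrowed. Reduced paths, and the recovery of length from a hyperbolic development, are due to B.~Hambly and T.~Lyons \cite{HL}; see also \cite{BG}. F.~Medwed \cite{Me} recently recovered the length of any reduced path from its full signature. We need to recover it from one scalar function, and Lemma~\ref{red} does this by a different argument. Lemma~\ref{tree} rests on a theorem of V.~P.~Potapov \cite{Po} and is a geometric relative of the Brodskii--Kisilevskii uniqueness theorem \cite{Br}. Darboux transformations were used as a discrete filament flow by T.~Hoffmann \cite{Ho} and by U.~Pinkall, B.~Springborn and S.~Weissmann \cite{PSW}; see also \cite{BLPT,CKPP}. Comparing a flow with better behaved commuting flows is the method of R.~Killip and M.~Vi\c{s}an \cite{KV}. The use of Galilean symmetry for polygons comes from \cite{HV}.

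\section{Rectifiable curves in 3-dimensional space}

We identify $\R^3$ with $su(2)$, spanned by the quaternion units $I=\mathrm{diag}(i,-i)$, $J$, $K$, so that $vw=-\ip vw+v\times w$. The unit quaternions form $SU(2)$, and the operator norm of a quaternion is its length.

Let $\gamma$ be a Lipschitz path with $T=\gamma_s$ and $|T|\le1$. Its {\bf frame} is the solution of
\begin{equation}\label{frame}
F_s=\lambda FT,\qquad F(0,\lambda)=1 .
\end{equation}
It is entire in $\lambda$, lies in $SU(2)$ for real $\lambda$, and satisfies
\begin{equation}\label{basic}
\|F(s,\lambda)^{-1}F(s',\lambda)\|\le e^{|s-s'||\mathrm{Im}\,\lambda|},\qquad
\partial_\lambda F(s,0)=\gamma(s)-\gamma(0).
\end{equation}
If paths with bounded Lipschitz constants converge uniformly, their frames converge locally uniformly. Indeed, the frames are equicontinuous and the tangents converge weakly, so one can pass to the limit in the integral form of (\ref{frame}).

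A {\bf periodic curve} of period $l>0$ is a Lipschitz map $\gamma:\R\to\R^3$ with $|T|=1$ a.e., together with $\rho\in SU(2)$ such that $T(s+l)=\rho T(s)\rho^{-1}$. Its {\bf monodromy} and {\bf discriminant} are
\[
M(\lambda)=F(l,\lambda)\rho,\qquad \Delta(\lambda)=\tfrac12\tr M(\lambda),
\]
and $F(s+l)=MF(s)\rho^{-1}$. The {\bf Bloch variety} is $w+w^{-1}=2\Delta(\lambda)$. The {\bf quasimomentum} $p$ is defined by $w=e^{ilp}$.

\begin{remark}\label{pot}
Let $q\in L^1_{loc}$ have period $l$, and let $\Psi(s,\Lambda)$ solve
\[
\Psi_s=\frac i2\begin{pmatrix}-\Lambda&q\\ \bar q&\Lambda\end{pmatrix}\Psi,\qquad \Psi(0,\Lambda)=1 .
\]
The curve considered in \cite{GS} has $T=\Omega^{-1}I\Omega$, where $\Omega=\Psi(\cdot,\Lambda_0)$. It is periodic with $\rho=\Omega(l)^{-1}$, and differentiation shows that $F=\Psi(s,\Lambda_0+2\lambda)^{-1}\Omega(s)$. Hence $M(\lambda)=\Psi(l,\Lambda_0+2\lambda)^{-1}$. Our Bloch variety is thus the one of \cite{GS}, with $\Lambda_0$ moved to the origin.
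\end{remark}

A real tree is a geodesic metric space in which any two points are joined by a unique arc. A piece $\gamma|_{[a,b]}$, $a<b$, is {\bf tree-like} if it factors through a continuous path $\varphi$ in a real tree with $\varphi(a)=\varphi(b)$. A curve is {\bf reduced} if it has no tree-like pieces.

A locally injective path in a real tree is injective. Therefore locally injective curves are reduced, and every tree-like piece contains arbitrarily short ones. All iterated integrals of a tree-like piece vanish \cite{HL,BGLY}. By the Picard series for (\ref{frame}),
\begin{equation}\label{treelike}
F(a,\cdot)=F(b,\cdot)\quad\hbox{if $\gamma|_{[a,b]}$ is tree-like.}
\end{equation}

Let $\cC$ be the space of {\bf closed curves}, that is, periodic curves with $\rho=1$ and $\gamma(s+l)=\gamma(s)$, of any length $l>0$ and taken up to shifts of $s$. For curves of lengths $l,l'$ put
\[
\dist(\gamma,\beta)=\min_\sigma\|\gamma(l\,\cdot+\sigma)-\beta(l'\,\cdot)\|_{H^1(0,1)} .
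\]
Weak convergence together with convergence of norms implies strong convergence. So curves converge in $\cC$ exactly when their lengths converge and suitable constant speed parametrizations converge uniformly. Smooth curves are dense: one mollifies, perturbs to an immersion and reparametrizes. We denote by $\cR\subset\cC$ the set of reduced curves. For a closed curve,
\[
M(s,\lambda)=F(s,\lambda)^{-1}F(s+l,\lambda)
\]
is the monodromy at the point $s$.

\section{Periodic spectral theory for rectifiable curves}

\subsection{A tree of entire functions}

We use the following facts from \cite[Chapters 6, 7, 11]{Bo}. Let $f$ be entire of exponential type $a$, with $|f|\le1$ on $\R$.
\begin{enumerate}
\item $|f(\lambda)|\le e^{a|\mathrm{Im}\,\lambda|}$, and $|f'|\le a$ on $\R$ (Phragm\'en--Lindel\"of, Bernstein).
\item If $f\not\equiv0$ is real on $\R$, then $\ln|f(re^{i\theta})|/(r\sin\theta)\to a$ as $r\to\infty$ for almost all $\theta\in(0,\pi)$ (Ahlfors--Heins).
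\item If $f\ge0$ on $\R$, then $f=f_1^2+f_2^2$ with real entire $f_1,f_2$ of type at most $a/2$ (Akhiezer).
\end{enumerate}
We also use Potapov's theorem \cite{Po}. It says that an entire matrix function which is unitary on $\R$, contractive in the upper half-plane and equal to $1$ at $0$ has the form $\Theta(x_0,\cdot)$. Here $\Theta_x=i\lambda\Theta H(x)$, $\Theta(0,\lambda)=1$, and $H\ge0$ is measurable with $\tr H=1$.

Let $\cG$ be the group of entire $2\times2$ matrix functions $G$ of exponential type with $G(0)=1$ and $G(\R)\subset SU(2)$. Put $d(G_1,G_2)=\tp(G_1^{-1}G_2)$.

\begin{lemma}\label{tree}
\begin{enumerate}
\item $d$ is a metric, and $|G_1'(0)-G_2'(0)|\le d(G_1,G_2)$.
\item Every $G\in\cG$ equals $F(a,\cdot)$ for a unit speed path of length $a=\tp G$.
\item $(\cG,d)$ is a real tree.
\end{enumerate}
\end{lemma}

\noindent Proof of Lemma~\ref{tree}. We have $\|G^{-1}\|=\|G\|$ because $\det G=1$, and the type is subadditive. A function of type zero in $\cG$ is bounded, hence equal to $1$. Bernstein's inequality for $G_1^{-1}G_2$ finishes the first part.

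Potapov's theorem applies to $e^{ia\lambda}G$, and comparing determinants gives $x_0=2a$. So $G=F(a,\cdot)$, where $T(s)=i(2H(2s)-1)\in su(2)$ and $|T|\le1$. Since $a=\tp G\le\int_0^a|T|\,ds$, we have $|T|=1$ a.e. By (\ref{basic}), $s\mapsto F(s,\cdot)$ is a geodesic from $1$ to $G$.

It remains to check the four-point condition
\[
d_{12}+d_{34}\le\max(d_{13}+d_{24},\,d_{14}+d_{23}),\qquad d_{jk}=d(G_j,G_k),
\]
which characterizes real trees among geodesic spaces \cite{Ch}. The number $2\ln\|G_j(\lambda)^{-1}G_k(\lambda)\|$ is the distance between two points of the hyperbolic space $SL_2(\C)/SU(2)$. That space satisfies the four-point condition up to an additive constant. Divide by $2\,\mathrm{Im}\,\lambda$, and let $\lambda\to\infty$ along a ray on which the Ahlfors--Heins limit holds for the real components of all $G_j^{-1}G_k$. The constant disappears and the distances tend to $d_{jk}$. This completes the proof.

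\begin{lemma}\label{red}
For a periodic curve $\tp\Delta\le l$, and the following are equivalent:
\begin{enumerate}
\item The curve is reduced.
\item The map $s\mapsto F(s,\cdot)$ is an isometric embedding of $\R$ in $\cG$.
\item $\tp\Delta=l$.
\end{enumerate}
\end{lemma}

\noindent Proof of Lemma~\ref{red}. By (\ref{basic}) the map $F$ is $1$-Lipschitz, $\tp\Delta\le\tp M\le l$, and $\gamma$ factors through $F$. If $\gamma$ is reduced, $F$ is therefore injective, and it runs monotonically along a geodesic. So $d(F(a),F(b))$ is the length of $F|_{[a,b]}$. By the first part of Lemma~\ref{tree} this is at least the length $b-a$ of $\gamma|_{[a,b]}$. Thus 1 implies 2, and the converse follows from (\ref{treelike}).

We have $F(ml)=M^m\rho^{-m}$ for $m\in\mathbb Z$. If 2 holds, then $M^2=2\Delta M-1$ gives $2l=\tp M^2\le\tp\Delta+l$. If 3 holds, then $\frac12\tr M^{2m}$ is a Chebyshev polynomial of degree $2m$ in $\Delta$ and has type $2ml$. Hence $d(F(-ml),F(ml))=2ml$ for all $m>0$, and $F$ is isometric. This completes the proof.

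\subsection{Bloch functions and the tangent vector}

Let $\mu=\xi+i\eta$ with $\eta>0$. Let $w$ be an eigenvalue of $M(\mu)$ with $|w|\ge1$, and put $u(\mu)=\ln|w|$. The function $u$ depends only on $\Delta$. It vanishes exactly on the {\bf spectrum} $\Sigma=\Delta^{-1}([-1,1])$.

Choose $\psi_0\neq0$ with $M(\mu)\psi_0=w^{-1}\psi_0$, and define the Bloch function $\psi(s)=F(s,\mu)^{-1}\psi_0$. Let $n(s)\in\R^3$ be the unit vector with $n\psi=i\psi$. For a closed curve and $\mu\notin\Sigma$, the vector $n(s)$ is a smooth function of the matrix $M(s,\mu)$.

\begin{lemma}\label{bloch}
\begin{enumerate}
\item We have $n(s+l)=\rho n(s)\rho^{-1}$ and
\begin{equation}\label{ric}
n_s=2\xi\,n\times T+2\eta\,(T-\ip nT n).
\end{equation}
\item We have $\int_0^l\ip nT ds=u(\mu)/\eta$, and so
\begin{equation}\label{delta}
\int_0^l|T-n|^2ds=2\Bigl(l-\frac{u(\mu)}\eta\Bigr)=:\delta(\mu)^2 .
\end{equation}
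\item For a reduced curve, $\delta(re^{i\theta})\to0$ as $r\to\infty$ for almost all $\theta\in(0,\pi)$.
\end{enumerate}
\end{lemma}

\noindent Proof of Lemma~\ref{bloch}. We have $\psi_s=-\mu T\psi$ and $\psi(s+l)=w\rho\psi(s)$. The orthogonal projection onto $\psi$ is $P=(1-in)/2$, and $\tr PT=i\ip nT$. Hence $(\ln|\psi|)_s=\eta\ip nT$, and integration gives the second part. Differentiating $P=\psi\psi^*/|\psi|^2$ gives
\[
P_s=-\mu TP+\bar\mu PT-2\eta\ip nT P,
\]
which is (\ref{ric}). Finally $u-\ln^+|\Delta|$ is bounded, so the last part follows from Lemma~\ref{red} and the Ahlfors--Heins theorem.

\section{Bloch varieties corresponding to closed curves}\label{sec:main}

We can now formulate the spectral characterization.

\begin{theorem}\label{main}
Let $l>0$.
\begin{enumerate}
\item Let $\gamma$ be a periodic curve of period $l$ which is not contained in a straight line. Then $T(s+l)=T(s)$ a.e.\ if and only if $\Delta(0)=\pm1$. Further, $\gamma(s+l)\equiv\gamma(s)$ if and only if $\Delta(0)=\pm1$ and $\Delta''(0)=0$.
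\item An entire function $\Delta$ is the discriminant of a reduced periodic curve of period $l$ if and only if
\begin{equation}\label{cond}
\Delta(\R)\subset[-1,1],\qquad \tp\Delta=l .
\end{equation}
It is the discriminant of a reduced closed curve of length $l$ if and only if, in addition, $\Delta(0)=1$ and $\Delta''(0)=0$.
\item Let $\Delta$ satisfy (\ref{cond}). The monodromy is a bijection from the reduced periodic curves with discriminant $\Delta$ and $\gamma(0)=0$ onto the matrices
\[
M=\Delta+\Delta_1I+\Delta_2J+\Delta_3K,\qquad \Delta^2+\Delta_1^2+\Delta_2^2+\Delta_3^2=1,
\]
where the $\Delta_j$ are real entire functions of type at most $l$.
\item For every periodic curve
\[
\int_0^l|T_s|^2ds=\lim_{\eta\to+\infty}8\eta\,\bigl(l\eta-u(i\eta)\bigr),
\]
where the left side is $+\infty$ if $T\notin H^1_{loc}$.
\end{enumerate}
\end{theorem}

Since $\Delta=\cos lp$, the condition $\Delta(0)=\pm1$ says that $0$ is a double point, and then $\Delta''(0)=\mp l^2p'(0)^2$. By Remark~\ref{pot}, the first part therefore contains the theorem of \cite{GS}. The last part picks out, in the list of the second, the curves with square integrable curvature.

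\medskip
\noindent Proof of Theorem~\ref{main}. In the first part $T$ is not parallel to a fixed line. So it has period $l$ exactly when $\rho=\pm1$, that is, when $\Delta(0)=\frac12\tr\rho=\pm1$. For any curve with $\rho=\pm1$, (\ref{basic}) and $\det F=1$ give
\begin{equation}\label{taylor}
\pm\Delta(\lambda)=1-\tfrac12\lambda^2|\gamma(l)-\gamma(0)|^2+O(\lambda^3).
\end{equation}
This proves the first part.

We prove the third part next. The monodromy of a curve has the stated form. For a reduced curve it determines $\rho=M(0)$ and $F(l)=M\rho^{-1}$. By Lemma~\ref{red}, $F|_{[0,l]}$ is the unique geodesic from $1$ to $F(l)$. It determines $\gamma$ on $[0,l]$ by (\ref{basic}), and hence everywhere.

Conversely, let $M$ be given and put $\rho=M(0)$. Then $M\rho^{-1}\in\cG$ has type $l$. Lemma~\ref{tree} gives a unit speed path on $[0,l]$ with $F(l)=M\rho^{-1}$. Extend it by $T(s+l)=\rho T(s)\rho^{-1}$. The resulting curve has monodromy $M$, and it is reduced by Lemma~\ref{red}.

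In the second part, (\ref{cond}) is necessary by unitarity and Lemma~\ref{red}. If it holds, Akhiezer's theorem gives $1-\Delta^2=\Delta_2^2+\Delta_3^2$, and the third part applies with $\Delta_1=0$. The statement on closed curves follows from (\ref{taylor}).

For the last part take $\mu=i\eta$, so that $8\eta(l\eta-u)=4\eta^2\delta^2$. By (\ref{ric}), $\int_0^l|n_s|^2\le4\eta^2\delta^2$. If this stays bounded along a sequence $\eta\to\infty$, then $n\to T$ in $L^2_{loc}$ and $n$ is bounded in $H^1_{loc}$. Therefore $\int_0^l|T_s|^2\le\liminf4\eta^2\delta^2$.

Now let $T\in H^1_{loc}$ and $A^2=\int_0^l|T_s|^2$. The periodic function $x=\ip nT$ satisfies
\[
x_s=2\eta(1-x^2)+\ip n{T_s},\qquad |\ip n{T_s}|\le|T_s|\sqrt{1-x^2}.
\]
Integration and the Cauchy inequality give $\int_0^l(1-x^2)\le A^2/4\eta^2$, and then $\int_0^l|x_s|\le A^2/\eta$. Since $\int_0^lx\ge0$, it follows that $x\to1$ uniformly. Hence
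\[
4\eta^2\delta^2=8\eta^2\int_0^l(1-x)\,ds\le(1+o(1))A^2 .
\]
Theorem~\ref{main} is proved.

\medskip
The spectral data thus control the length. This gives strong compactness.

\begin{lemma}\label{compact}
Let $\gamma_j\to\gamma$ in $\cR$; a constant sequence is allowed. Let $\cK$ consist of all closed curves having the same length and discriminant as $\gamma$ or as one of the $\gamma_j$. Then $\cK\subset\cR$, and every sequence in $\cK$ which stays in a bounded part of $\R^3$ has a subsequence converging in $\cK$.
\end{lemma}

\noindent Proof of Lemma~\ref{compact}. The inclusion follows from Lemma~\ref{red}. Along a subsequence, the lengths and discriminants converge to the data $l,\Delta$ of one of the curves $\gamma,\gamma_j$, and the constant speed parametrizations converge uniformly. The limit path has length at most $l$. The frames converge, so its monodromy has half-trace $\Delta$, and its length is at least $\tp\Delta=l$. Hence it has constant speed, and the convergence takes place in $\cC$.

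\section{Darboux transformations and periodic solutions of the Filament Equation}\label{sec:flow}

\subsection{Zero curvature and weak solutions}

By a {\bf smooth solution} we mean a smooth family of closed unit speed curves of length $l$ with $\gamma_t\times T=T_s$. This is (\ref{fil}) up to a time-dependent shift of $s$. Every smooth closed curve is the initial value of a global smooth solution; see \cite{DW,JS}. The equation is equivalent to
\[
U_t-V_s=[U,V],\qquad U=\lambda T,\qquad V=\lambda\gamma_t+2\lambda^2T,
\]
which is the compatibility condition of $F_s=FU$ and $F_t=FV$. Hence $M_s=[M,U]$ and $M_t=[M,V]$.

Fix $\lambda_1,\dots,\lambda_k\in\C$, $k\ge0$. A closed curve has the {\bf lift}
\[
Z(s)=\bigl(\gamma(s),M(s,\lambda_1),\dots,M(s,\lambda_k)\bigr)\in E=\R^3\times SL_2(\C)^k .
\]
For $v\in\R^3$ define vector fields on $E$ by
\[
X_v=\bigl(v,(\lambda_j[M_j,v])_j\bigr),\qquad W_v=\bigl(0,(\lambda_j^2[M_j,v])_j\bigr).
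\]
Then $Z_s=X_T$, and $Z_t=X_{\gamma_t}+2W_T$ for a smooth solution.

A {\bf test form} is a choice of $\lambda_1,\dots,\lambda_k$ and of a smooth real $1$-form $\alpha$ on $E$. Define $B:E\to\R^3$ by $d\alpha(X_v,X_{v'})=\ip B{v\times v'}$, and put
\[
f_\alpha(\gamma)=\oint_Z\alpha,\qquad
g_\alpha(\gamma)=\int_0^l\bigl(2\,d\alpha(W_T,X_T)-\ip{X_TB}T\bigr)(Z(s))\,ds .
\]
Both functions are continuous on $\cC$ and depend only on $\alpha$ near $Z$. For a smooth solution
\[
\frac d{dt}f_\alpha=\int_0^l d\alpha(Z_t,Z_s)\,ds=\int_0^l\bigl(\ip B{T_s}+2\,d\alpha(W_T,X_T)\bigr)ds,
\]
and integration by parts gives
\begin{equation}\label{weak}
\frac d{dt}f_\alpha(\gamma(t))=g_\alpha(\gamma(t)).
\end{equation}
A {\bf weak solution} is a continuous path in $\cC$, defined on an interval containing $0$, which has constant length and satisfies (\ref{weak}) for all test forms. For $k=0$, (\ref{weak}) is the identity used in \cite{JS}. The lift separates different branches of a curve passing through one point.

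\begin{lemma}\label{weaklem}
\begin{enumerate}
\item A weak solution with $\gamma(0)\in\cR$ has constant discriminant, and so stays in $\cR$.
\item If $\gamma,\beta\in\cR$ and $f_\alpha(\gamma)=f_\alpha(\beta)$ for all compactly supported test forms, then $\gamma=\beta$.
\item The weak solutions with values in a set $\cK$ from Lemma~\ref{compact} are uniformly equicontinuous.
\end{enumerate}
\end{lemma}

\noindent Proof of Lemma~\ref{weaklem}. If $\Delta$ is not constant in $\lambda$, choose $\lambda_1=\mu\notin\Sigma$ with $\eta>0$. Let $\alpha_0$ be equal to $\ip{n(M_1)}{dx}$ near the lift, where $x$ is the coordinate in $\R^3$. By Lemma~\ref{bloch}, $f_{\alpha_0}=u(\mu)/\eta>0$.

Add an arbitrary point $\lambda_2$, and let $\chi$ be the real or imaginary part of $\tr M_2$. The fields $X_v,W_v$ annihilate $\chi$, so $f_{\chi\alpha_0}=\chi f_{\alpha_0}$ and $g_{\chi\alpha_0}=\chi g_{\alpha_0}$. By (\ref{weak}), $\chi$ is constant in time as long as $f_{\alpha_0}\ne0$. Thus the set of times at which $\Delta$ equals its initial value is open. It is also closed, and Lemma~\ref{red} finishes the first part.

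Let $\gamma\ne\beta$. By the third part of Theorem~\ref{main}, the pairs $(\gamma(s),M_\gamma(s,\cdot))$ and $(\beta(s'),M_\beta(s',\cdot))$ differ for all $s,s'$. By compactness, finitely many $\lambda_j$ make the two lifts disjoint. Take $\alpha_0$ for $\gamma$, and cut it off so that it vanishes near the lift of $\beta$. This proves the second part.

If the third part fails, there are solutions $\beta_j$ and times with $t_j-t_j'\to0$ and $\dist(\beta_j(t_j),\beta_j(t_j'))=c>0$; equality is obtained by continuity. Translations of $\R^3$ preserve weak solutions and $\cK$, so we may assume that these curves are bounded. By Lemma~\ref{compact} they converge, along a subsequence, to two curves at distance $c$. For compactly supported $\alpha$ the function $g_\alpha$ is bounded on $\cK$. By (\ref{weak}), $f_\alpha$ then has the same value on both limits. This contradicts the second part.

\subsection{Darboux transformations}

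Let $\gamma$ be closed and let $\mu=\xi+i\eta\notin\Sigma$, $\eta>0$. Put
\[
a=-\frac\xi{|\mu|^2},\quad b=-\frac\eta{|\mu|^2},\quad z=a+bn,\quad R(s,\lambda)=1+\lambda z(s).
\]
The {\bf Darboux transform} of $\gamma$ is $D_\mu\gamma=\gamma+bn$. Its algebraic properties are classical for smooth curves. We include the proofs because they are needed without smoothness.

\begin{lemma}\label{darb}
\begin{enumerate}
\item $D_\mu\gamma$ is a closed unit speed curve with monodromy $R^{-1}M(s,\lambda)R$. The map $D_\mu$ is continuous and preserves $l$ and $\Delta$.
\item $D_\mu D_\nu\gamma=D_\nu D_\mu\gamma$ as parametrized curves.
\item $D_\mu$ takes weak solutions in $\cR$ to weak solutions.
\end{enumerate}
\end{lemma}

\noindent Proof of Lemma~\ref{darb}. The polynomial $\det R$ has simple zeros $\mu,\bar\mu$, and the image of $R(s,\mu)$ is $\C\psi(s)$. Since $\psi_s=-U\psi$ at $\lambda=\mu$, the columns of $R_s+UR$ at this point are multiples of $\psi$. The adjugate of $R$ annihilates them. So $\tilde U=R^{-1}(R_s+UR)$ has no pole at $\mu$, and by reality none at $\bar\mu$. It is therefore a polynomial, and its behaviour at $0$ and at $\infty$ gives
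\begin{equation}\label{tT}
\tilde U=\lambda\tilde T,\qquad \tilde T=T+z_s=z^{-1}Tz .
\end{equation}
Thus $D_\mu\gamma$ has unit speed and frame $R(0,\lambda)^{-1}F(s,\lambda)R(s,\lambda)$. It depends continuously on $\gamma$ because $n$ does, uniformly in $s$, and the length is preserved.

Let $\mu\ne\nu$. Each order of composition gives a quadratic polynomial $Q$, the product of the two factors $R$, with $Q(0)=1$. Both have the same determinant. In both cases the images of $Q(\mu)$ and $Q(\nu)$ are the Bloch lines of $\gamma$ at $\mu$ and $\nu$. As above, $Q_1^{-1}Q_2$ has no poles. It is bounded at infinity, so it equals $1$. The new curve is $\gamma$ plus the vector part of $Q'(0)$, which proves the second part.

For a smooth solution we can normalize $\psi$ so that also $\psi_t=-V\psi$. The same argument gives
\[
R^{-1}(R_t+VR)=\lambda(\gamma_t+z_t)+2\lambda^2\tilde T .
\]
Zero curvature is gauge invariant, so $D_\mu\gamma$ is again a smooth solution.

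Now let $\alpha$ be a test form with all $\lambda_j\ne\mu,\bar\mu$. The lift of $D_\mu\gamma$ is a smooth function of the lift of $\gamma$ for $\lambda_1,\dots,\lambda_k,\mu$. Pulling $\alpha$ back, we get a test form $\alpha'$ with $f_\alpha\circ D_\mu=f_{\alpha'}$ near a given isospectral set. Differentiating along smooth solutions gives $g_\alpha\circ D_\mu=g_{\alpha'}$ on smooth curves, and by density on all curves near that set. So (\ref{weak}) for $\gamma(t)$ and $\alpha'$ is (\ref{weak}) for $D_\mu\gamma(t)$ and $\alpha$. The integrated form of (\ref{weak}) is continuous in the $\lambda_j$, so the restriction on them can be dropped. This completes the proof.

\medskip
For large $\mu$, a Darboux transformation is mainly a shift along the curve, which is invisible in $\cC$. The next term is the filament flow for the time
\[
\tau(\mu)=-\frac{ab}2=-\frac{\xi\eta}{2|\mu|^4}.
\]

\begin{lemma}\label{step}
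Let $\alpha$ be a compactly supported test form and $\ve=1/|\mu|$. For all closed curves of length $l$ and all sufficiently large $\mu\notin\Sigma$ with $\eta>0$,
\[
|f_\alpha(D_\mu\gamma)-f_\alpha(\gamma)-\tau(\mu)g_\alpha(\gamma)|\le C\ve^2(\ve+\delta(\mu)).
\]
The constant $C$ and the threshold for $|\mu|$ depend only on $\alpha$ and $l$.
\end{lemma}

\noindent Proof of Lemma~\ref{step}. Put $e(s)=\ve+|T-n|$. We have $|z|=\ve$, and by (\ref{ric})
\begin{equation}\label{inv}
|n_s|\le2e/\ve,\qquad n\times T=-\tfrac12(a\,n_s+b\,n\times n_s).
\end{equation}
For $0\le r\le1$ let $R_r=1+\lambda rz$. Join the two lifts by
\[
Z_r=\bigl(\gamma+rbn,\ (R_r^{-1}MR_r)(s,\lambda_j)\bigr).
\]
By (\ref{tT}), $zz_s=Tz-zT=O(\ve e)$. Hence at $\lambda=\lambda_j$
\begin{align*}
R_r^{-1}\partial_rR_r&=\lambda z-r\lambda^2z^2+O(\ve^3),\\
R_r^{-1}(\partial_sR_r+\lambda TR_r)&=\lambda(T+rz_s)+r(1-r)\lambda^2(Tz-zT)+O(\ve^2).
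\end{align*}
Scalars drop out of commutators, and the vector part of $z^2$ is $2abn$. With the fields evaluated at $Z_r$, we obtain
\[
\partial_rZ_r=bX_n-2rab\,W_n+O(\ve^3),\qquad \partial_sZ_r=X_{T+rbn_s}+O(\ve e).
\]
Since $Z_r-Z=O(\ve)$ and $bn_s=O(e)$, it follows that
\[
d\alpha(\partial_rZ_r,\partial_sZ_r)=b\ip{B(Z_r)}{n\times(T+rbn_s)}-2rab\,d\alpha(W_T,X_T)(Z)+O(\ve^2e).
\]
By Stokes' formula, the integral of this over $r$ and $s$ is $f_\alpha(D_\mu\gamma)-f_\alpha(\gamma)$.

By (\ref{inv}), the first term on the right equals
\[
-\tfrac12ab\ip{B(Z_r)}{n_s}+(r-\tfrac12)b^2\ip{B(Z_r)}{n\times n_s}.
\]
We have $\int_0^1(r-\frac12)B(Z_r)\,dr=O(\ve)$, so the second summand contributes $O(\ve^2e)$. We integrate the first summand by parts in $s$ and use $\partial_sZ_r=X_T(Z)+O(e)$ and $n=T+O(e)$. It becomes $\frac12ab\ip{X_TB}T(Z)+O(\ve^2e)$.

The total is $-\frac12ab\,g_\alpha(\gamma)+O(\ve^2\int_0^le\,ds)$. Now (\ref{delta}) completes the proof.

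\subsection{The Cauchy problem}

\begin{lemma}\label{product}
Let $\gamma(t)$ be a weak solution with $\gamma(0)\in\cR$. Consider a sequence of finite lists $\mu_1,\dots,\mu_N\notin\Sigma$ in the upper half-plane such that:
\begin{enumerate}
\item $\sum_j|\mu_j|^{-2}$ is bounded, and $\max_j(|\mu_j|^{-1}+\delta(\mu_j))\to0$.
\item The numbers $\tau(\mu_j)$ have the same sign, and $\sum_j\tau(\mu_j)$ tends to $t$ within the interval of definition.
\end{enumerate}
Then $D_{\mu_1}\cdots D_{\mu_N}\gamma(0)\to\gamma(t)$ in $\cC$.
\end{lemma}

\noindent Proof of Lemma~\ref{product}. Let $\cK$ be the set of curves with the length and discriminant of $\gamma(0)$, and let $\alpha$ have compact support. By Lemma~\ref{compact}, $g_\alpha$ is uniformly continuous on $\cK$. By Lemma~\ref{weaklem} there is a function $\omega$, tending to $0$ at $0$, such that every weak solution $\beta$ in $\cK$ satisfies
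\[
|f_\alpha(\beta(t'+\tau))-f_\alpha(\beta(t'))-\tau g_\alpha(\beta(t'))|\le|\tau|\,\omega(|\tau|).
\]

Put $\tau_j=\tau(\mu_j)$, $t_j=\tau_1+\dots+\tau_j$ and $\beta_j(\cdot)=D_{\mu_{j+1}}\cdots D_{\mu_N}\gamma(\cdot)$. By Lemma~\ref{darb} these are weak solutions in $\cK$, and $\beta_{j-1}=D_{\mu_j}\beta_j$. We compare the last inequality with Lemma~\ref{step} at the curve $\beta_j(t_{j-1})$. Since $|\tau_j|\le|\mu_j|^{-2}$,
\[
|f_\alpha(\beta_j(t_j))-f_\alpha(\beta_{j-1}(t_{j-1}))|\le|\mu_j|^{-2}\bigl(C|\mu_j|^{-1}+C\delta(\mu_j)+\omega(|\tau_j|)\bigr).
\]
The sum over $j$ tends to zero, and $\beta_N=\gamma$. Hence $f_\alpha(\beta_0(0))\to f_\alpha(\gamma(t))$.

For some $\alpha$ this limit is not zero, so the curves $\beta_0(0)$ remain in a bounded part of $\R^3$. By Lemmas~\ref{compact} and \ref{weaklem} they converge to $\gamma(t)$.

\begin{theorem}\label{flow}
\begin{enumerate}
\item Every reduced closed curve $\gamma$ is the initial value of a weak solution $\Phi_t\gamma$, $t\in\R$. It is unique on every interval containing $0$.
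\item The map $\Phi:\R\times\cR\to\cR$ is a continuous flow which preserves the length and the Bloch variety. It is the unique continuous extension of the flow (\ref{fil}) on smooth curves.
\item For $t\ne0$ and almost every $\theta\in(0,\pi)$ with $t\sin2\theta<0$,
\[
\Phi_t\gamma=\lim_{r\to\infty}D_\mu^N\gamma,\qquad \mu=re^{i\theta},\quad N=[t/\tau(\mu)] .
\]
\end{enumerate}
\end{theorem}

\noindent Proof of Theorem~\ref{flow}. We have $\tau(re^{i\theta})=-\sin2\theta/4r^2$, so $N/r^2$ is bounded. By Lemmas~\ref{bloch} and \ref{product}, every weak solution is given by the formula of the third part. This proves uniqueness.

Let $\gamma_j\to\gamma$ in $\cR$, and suppose that each $\gamma_j$ has a global weak solution. These solutions lie in the set $\cK$ of Lemma~\ref{compact} and are equicontinuous by Lemma~\ref{weaklem}. In particular they are bounded in $\R^3$ on bounded time intervals. By the Arzel\`a--Ascoli theorem a subsequence converges locally uniformly in $t$. The limit is a weak solution, because $f_\alpha$ and $g_\alpha$ are continuous. By uniqueness the whole sequence converges.

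Taking the $\gamma_j$ smooth proves existence. Taking them arbitrary then proves continuity. The group property follows from uniqueness, and the extension is unique because smooth curves are dense. Theorem~\ref{flow} is proved.

\begin{remark}
Suppose smooth closed curves converge uniformly, together with their lengths, to a rectifiable Jordan curve. By Theorem~\ref{flow} the tangents of the corresponding solutions converge strongly at every time, after shifts of $s$. So the limit in the construction of \cite{JS} is unique, loses no length and has no oscillations. Its mass as a current can drop only if the curve runs over the same set in opposite directions. The shifts of $s$ cannot be avoided; see \cite{JS2}.
\end{remark}

\section{Polygons and the exact domain of the flow}\label{sec:poly}

The remaining results come from a Galilean symmetry of polygons.

\begin{lemma}\label{gal}
Let $\gamma$ be a reduced closed polygon whose sides are integer multiples of $\ell$. Let $\Lambda$ be a positive integer multiple of $2\pi/\ell$, let $t>0$ and $\sigma=4\Lambda t$. Then, for a suitable initial point on $\Phi_t\gamma$ and some $c\in SU(2)$, the monodromy and the frame of $\Phi_t\gamma$ satisfy
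\begin{align}
M(0,\lambda+\Lambda)&=c\,M(\sigma,\lambda)\,c^{-1},\label{galM}\\
\|F(s,\lambda+\Lambda)^{-1}F(s',\lambda+\Lambda)\|&=\|F(s+\sigma,\lambda)^{-1}F(s'+\sigma,\lambda)\|.\label{galF}
\end{align}
\end{lemma}

\noindent Proof of Lemma~\ref{gal}. Start $\gamma$ at a vertex. Its monodromy is a product of factors $e^{\lambda\ell T_j}$, so it has period $\Lambda$. The discriminant is a trigonometric polynomial of type $l$. Hence $u(\xi+i\eta)=l\eta+O(1)$ and $\delta(\xi+i\eta)=O(\eta^{-1/2})$ as $\eta\to\infty$, uniformly in $\xi$.

Put $\mu_j=i\eta-j\Lambda$, $m=[\sigma\eta]$, $N=[\eta^2]$, and define the parametrized curves
\[
\beta=D_{\mu_1}^m\cdots D_{\mu_N}^m\gamma,\qquad \beta'=D_{\mu_2}^m\cdots D_{\mu_{N+1}}^m\gamma .
\]
As $\eta\to\infty$, the sums $m\sum_j|\mu_j|^{-2}$ are bounded, and
\[
m\sum_j\tau(\mu_j)\to\frac\sigma{2\Lambda}\int_0^\infty\frac{x\,dx}{(1+x^2)^2}=t .
\]
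By Lemma~\ref{product} both curves tend to $\Phi_t\gamma$ in $\cC$. Along a subsequence they converge uniformly to parametrizations $\beta_\infty,\beta'_\infty$ of this curve.

The transformation $D_\mu$ acts on $M(0,\cdot)$ by conjugation with $1+\lambda z(0)$, and $z(0)$ is determined by $M(0,\mu)$. We have
\[
1+(\lambda+\Lambda)z=(1+\lambda z')(1+\Lambda z),\qquad z'=z(1+\Lambda z)^{-1}.
\]
Since $a+ib=-1/\bar\mu$, the quaternion $z'$ is the one built from the same $n$ and the point $\mu-\Lambda$. So the substitution $\lambda\to\lambda+\Lambda$ turns $D_\mu$ into $D_{\mu-\Lambda}$, up to conjugation by a constant quaternion. By induction, $M_\beta(0,\lambda+\Lambda)$ and $M_{\beta'}(0,\lambda)$ are conjugate by a constant element of $SU(2)$. The same holds for the limits.

It remains to compare the initial points. For every curve $\zeta$ isospectral to $\gamma$, with tangent $T$, (\ref{delta}) gives
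\[
\|D_\mu\zeta-\zeta(\cdot+b)\|_{L^2}\le|b|\Bigl(\delta(\mu)+\sup_{|h|\le|b|}\|T(\cdot+h)-T\|_{L^2}\Bigr).
\]
By Lemma~\ref{compact} the supremum tends to $0$ with $b$, uniformly in $\zeta$. Adding $m$ such estimates, we see that $D_\mu^m\zeta$ differs from $\zeta(\cdot+mb)$ by $o(m|b|)$ for $\mu=\mu_1,\mu_{N+1}$. At $\mu_1$ we have $mb\to-\sigma$, and at $\mu_{N+1}$ we have $mb\to0$. By Lemma~\ref{darb}, $D_{\mu_1}^m\beta'=D_{\mu_{N+1}}^m\beta$. Hence $\beta'_\infty(\cdot-\sigma)=\beta_\infty$, and (\ref{galM}) follows.

In particular $M(0,\Lambda)=1$. The functions
\[
F(s,\lambda+\Lambda)F(s,\Lambda)^{-1}\qquad\hbox{and}\qquad cF(\sigma,\lambda)^{-1}F(\sigma+s,\lambda)c^{-1}
\]
are frames of unit speed curves with $l$-periodic tangents. By (\ref{galM}) these curves have the same monodromy. By the third part of Theorem~\ref{main} the frames coincide, which gives (\ref{galF}).

\begin{theorem}\label{talbot}
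Let $\gamma$ be a reduced closed polygon whose sides are integer multiples of $\ell$. If $\pi t/\ell^2$ is rational, then $\Phi_t\gamma$ is a polygon.
\end{theorem}

For a regular polygon these are the rational times of \cite{HV}. We do not derive the formulas proposed there for the number of sides and the angles.

\medskip
\noindent Proof of Theorem~\ref{talbot}. Reversing the orientation reverses time, so let $t>0$. Choose $\Lambda$ in Lemma~\ref{gal} with $\sigma\in l\mathbb Z$. Then $M(\lambda+\Lambda)=cM(\lambda)c^{-1}$. Write $c=e^{\Lambda v}$ with $v\in\R^3$. The function $G=e^{-\lambda v}Me^{\lambda v}\in\cG$ has period $\Lambda$. So it is a finite sum
\[
G=\sum_{j=-m,-m+2,\dots,m}C_je^{ijh\lambda},\qquad h=\pi/\Lambda .
\]

If $m>0$, then $\det G=1$ gives $\det C_m=0$. Choose a unit vector $n$ with $nC_m=iC_m$. By reality $nC_{-m}=-iC_{-m}$. Hence $e^{-h\lambda n}G$ has the same form with $m-1$ in place of $m$. By induction, $M$ is a finite product of factors $e^{\lambda v_j}$ with $v_j\in\R^3$.

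Thus $1$ and $M$ are joined in the tree $\cG$ by finitely many geodesic segments of the form $G_je^{\lambda rv_j}$, $0\le r\le1$. The geodesic $F|_{[0,l]}$ lies in their union. On each segment the derivative at $\lambda=0$ is affine in $r$. By (\ref{basic}), $\Phi_t\gamma$ is a polygon. Theorem~\ref{talbot} is proved.

\medskip
Finally, the class $\cR$ in Theorem~\ref{flow} cannot be enlarged by a single curve.

\begin{theorem}\label{sharp}
If a closed curve $\gamma$ is not reduced, there are smooth closed curves $\gamma_i\to\gamma$ and times $t_i\to0$ such that $\Phi_{t_i}\gamma_i$ does not converge to $\gamma$.
\end{theorem}

\noindent Proof of Theorem~\ref{sharp}. Let $\gamma|_{[s_1,s_2]}$ be tree-like, with $s_2-s_1<l$, and put $\kappa=1-(s_2-s_1)/2l<1$.

We first approximate $\gamma$ by polygons. Take a fine partition of a period containing $s_1$ and $s_2$. Its points in $[s_1,s_2]$ span a finite subtree of the tree through which the piece factors. Between two successive partition times the path passes, in order, through all vertices of the subtree on the corresponding geodesic. Add these passage times to the partition. The inscribed polygon then contains a closed walk on a finite polygonal tree.

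Perturb the edges of this tree and the other sides to make their lengths rational. Close the polygon with two short sides of equal rational length. We obtain a polygon $P$ arbitrarily close to $\gamma$, of length $l'$, with a tree-like piece of length close to $s_2-s_1$. By (\ref{treelike}), $\tp\Delta_P\le\kappa l'$.

Regard $P$ as equilateral, with more than two sides of length $\ell$. It is a limit of reduced closed equilateral polygons $P_j$ with the same side length and number of sides. Indeed, suppose that successive directions satisfy $T_{k+1}=-T_k$. By closedness, some direction $T_{k'}$ with $k'\ne k$ differs from $T_{k+1}$. Rotate $T_{k+1}$ and $T_{k'}$ slightly about their sum, or about a transversal axis if the sum is zero. This removes the reversal and creates no new one.

Put $\Lambda=2\pi/\ell$, $\sigma=l'/k$ for a large integer $k$, and $t=\sigma/4\Lambda$. Parametrize $\Phi_tP_j$ as in Lemma~\ref{gal}. After translations, a subsequence converges uniformly to a closed $1$-Lipschitz path $\beta$. Let $F$ be its frame and $M=F(l')$. Then $\frac12\tr M=\Delta_P$, and (\ref{galF}) passes to the limit.

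A real shift of $\lambda$ does not change the type. So the points $x_j=F(j\sigma)\in\cG$ have distances $d(x_j,x_{j+m})=h_m$ independent of $j$, and $h_1\le\sigma$. Successive segments $[x_{j-1},x_j]$ and $[x_j,x_{j+1}]$ of the tree overlap in length $h_1-h_2/2$. There are two cases.
\begin{enumerate}
\item If $h_2\le h_1$, all these segments have the same midpoint, and $h_m\le h_1$.
\item If $h_2>h_1$, the overlaps at the two ends of a segment are disjoint, and $h_m=h_1+(m-1)(h_2-h_1)$. The recursion $M^{m+1}=2\Delta_PM^m-M^{m-1}$ gives $h_{mk}=\tp M^m\le l'+(m-1)\kappa l'$. Hence $h_2-h_1\le\kappa\sigma$.
\end{enumerate}
In both cases $h_m\le\sigma+\kappa m\sigma$. By Lemma~\ref{tree},
\[
|\beta(s)-\beta(s')|\le d(F(s),F(s'))\le\kappa|s-s'|+3\sigma .
\]

For large $j$ the curve $\Phi_tP_j$ satisfies this bound with $4\sigma$ in place of $3\sigma$. By Theorem~\ref{flow}, the evolution of a smooth curve close enough to $P_j$ satisfies it with $5\sigma$, for $|s-s'|\le l'$. Now let $P\to\gamma$ and $\sigma,t\to0$. We obtain smooth $\gamma_i\to\gamma$ and $t_i\to0$ such that every uniform limit of the arclength parametrizations of $\Phi_{t_i}\gamma_i$ is $\kappa$-Lipschitz. The unit speed curve $\gamma$ is not. Theorem~\ref{sharp} is proved.

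\end{document}
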